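\documentclass{amsart}

\usepackage[english]{babel}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage{enumerate}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{que}[thm]{Question}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\ideal}[1]{{\left\langle#1\right\rangle}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\J}{\mathscr{J}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\pp}{\mathfrak{p}}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sing}{Sing}

\begin{document}

\title[Sharp bounds for free divisors]{Sharp bounds for free divisors in terms of their singularities in codimension one}
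\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an indecomposable free divisor germ in $\CC^n$ of multiplicity $m$ satisfies $n\le m\le3\eps+1$, where $\eps$ is a weighted count of its non-nodal singularities in codimension one.
The bound is attained for every $\eps$.
The case $\eps=0$ answers a question of Faber, and for $\eps=1$ there are exactly eight germs.
We also extend the Dimca--Greuel inequality $\mu/\tau<4/3$ from plane curves to free divisors in $\CC^n$, with optimal constant $2n/(n+1)$.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

A reduced hypersurface germ $D$ in $X=(\CC^n,0)$ is a free divisor if its module $\Der_X(-\log D)$ of logarithmic derivations is free (see \cite[\S1]{Sai80}).
Its Jacobian ideal is then determined by what happens in codimension one on $D$.
One may therefore hope that the singularities in codimension one control the whole germ.
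The first test of this hope is the following

\begin{que}[{Faber~\cite[Que.~5]{Fab15}}]\label{faber}
Must a free divisor whose singularities in codimension one are normal crossings have normal crossings everywhere?
\end{que}

The answer was shown to be positive for divisors with smooth normalization (see Granger--Schulze~\cite[Thm.~1.8]{GS14} and Faber~\cite{Fab15}), and in the presence of a positive grading.

\begin{thm}[{Liao--Schulze~\cite[Thm.~3]{LS14}}]\label{ls}
Question~\ref{faber} has a positive answer for quasihomogeneous germs.
\end{thm}

These results say nothing once a single cusp is present in codimension one.
We shall treat all free divisors, with no hypothesis on homogeneity or on the singularities in codimension one.

Denote by $\J_D\subset\OO_D$ the Jacobian ideal and by $\tilde D$ the normalization of $D$.
For an $(n-2)$-dimensional irreducible component $Z$ of $\Sing D$, let $\tau_Z$ and $\delta_Z$ be the lengths of $\OO_D/\J_D$ and $\OO_{\tilde D}/\OO_D$ at the prime ideal of $Z$, and set $\eps_Z:=\tau_Z-\delta_Z$.
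Define
\[
\tau:=\sum_Z\tau_Z\mult(Z),\quad
\delta:=\sum_Z\delta_Z\mult(Z),\quad
\eps:=\tau-\delta=\sum_Z\eps_Z\mult(Z).
\]
We call $\eps=\eps(D)$ the \emph{defect} of $D$.
We say that $Z$ is \emph{nodal} if $D$ is normal crossing at the general point of $Z$.
Then $\eps_Z=0$, and $\eps_Z\ge1$ in all other cases (see \cite[Thm.~1.6]{GS14} or Lemma~\ref{generic}).
For instance $\eps_Z=1$ if $D$ has a cusp, a tacnode or an ordinary triple point transversal to $Z$.

Throughout, $m$ is the multiplicity of $D$ and $r$ is the number of its irreducible components.
The \emph{product} of divisors $D_1\subset X_1$ and $D_2\subset X_2$ is $(D_1\times X_2)\cup(X_1\times D_2)$, and $D_1\times X_2$ is a \emph{suspension} of $D_1$.
We call $D$ \emph{indecomposable} if it is isomorphic to no product and to no suspension of a divisor in fewer variables.
Every free divisor is a suspension of a product of indecomposable ones, and their defects add up (see \S\ref{products}).
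Our main result bounds these factors.

\begin{thm}\label{main}
Any indecomposable free divisor germ in $(\CC^n,0)$ satisfies
\[
n\le m\le\eps+r\le3\eps+1.
\]
For every value of $\eps$ there is such a germ with $n=3\eps+1$, and an irreducible one with $n=\eps+1$.
\end{thm}

\begin{cor}\label{structure}
Up to suspension and normal crossing factors, a free divisor germ of defect $\eps$ has multiplicity at most $4\eps$ and depends on at most $4\eps$ variables.
In particular, Question~\ref{faber} has a positive answer.
\end{cor}

Theorem~\ref{ls} is the quasihomogeneous case of $\eps=0$.
As an example with $\eps>0$, let $D$ be an irreducible unsuspended free divisor with only nodes and cusps in codimension one.
By Theorem~\ref{main} its cuspidal locus has multiplicity at least $m-1\ge n-1$.

In the first case beyond normal crossings we obtain a complete list.

\begin{thm}\label{one}
Up to isomorphism there are exactly eight indecomposable free divisor germs of defect one.
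They are defined by
\begin{align*}
n=2:&\quad x^2+y^3,\quad y(x^2+y),\quad xy(x+y),\\
n=3:&\quad xy(x+yz),\quad y(x^2+yz),\quad y(x^2+y^2z),\quad y(x^2+yz^2),\\
n=4:&\quad xy(xz+yt).
\end{align*}
\end{thm}

Divisors of this kind are familiar (see \cite{GMNS09,BC13,MS13}); the point is that there are no others.
It follows that free divisors with $\eps\le1$ are automatically quasihomogeneous.
This fails for $\eps=2$ (see Example~\ref{moduli}).

In a fixed dimension the defect grows quadratically with $m$, and it also bounds the nodal part of the singular locus.
Denote by $\mu$ the Milnor number of a generic plane section of $D$ through the origin, that is, Teissier's invariant $\mu^{(2)}$ (see \cite{Tei73}).

\begin{thm}\label{ratio}
Any free divisor germ $D$ in $(\CC^n,0)$, $n\ge2$, satisfies
\begin{enumerate}[(a)]
\item $m(m-n)\le2n(\eps-m+r)$,
\item $\delta\le n\eps+(n-1)m/2$,
\item $2n\tau\ge(n+1)\mu+2m-n-1$.
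\end{enumerate}
If $D$ is singular, then
\[
\frac\mu\tau<\frac{2n}{n+1}.
\]
For every $n\ge2$ there is a sequence of irreducible free divisor germs in $(\CC^n,0)$ with $m\to\infty$, $m^2/\eps\to2n$, $\delta/\eps\to n$ and $\mu/\tau\to2n/(n+1)$.
\end{thm}

All reduced plane curves are free, and for them $\mu$, $\tau$ and $\delta$ have their usual meaning.
In this case the inequality $\tau-\delta\ge m-r$ is known (see \cite{DH88,DG18}).
The bound $\mu/\tau<4/3$ was proposed by Dimca and Greuel~\cite{DG18}, who showed that the constant cannot be lowered.
It was proved for branches in \cite{AABM21,GH20,Wan20}, and in general by Almir\'on~\cite{Alm22} using theorems of Wahl and Tomari on surface singularities.
Our argument is independent of these results and gives an elementary proof for $n=2$.

The proofs are organized as follows.

In \S\ref{projection}, we project $D$ to a hyperplane.
Freeness turns $\J_D$ into a free module over the functions on this hyperplane.
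The defect is then the sum of a ramification term and the order of a determinant formed from the roots of the equation of $D$ and their derivatives (see Proposition~\ref{formula}).

In \S\ref{alternants}, we estimate this order in two ways, using first the monodromy of the roots and then their mutual contact (see Propositions~\ref{first} and \ref{second}).

In \S\ref{products}, we deduce from a criterion of Faber~\cite{Fab13} that the components of an indecomposable free divisor are connected through non-nodal singularities.
This bounds their number (see Proposition~\ref{components}).

In \S\ref{defectone}, we analyze these estimates for $\eps=1$, and in \S\ref{examples} we construct the extremal examples.
We also show that no finite list as in Theorem~\ref{one} exists for general $\eps$, even up to homeomorphism.

\section{The Jacobian ideal under projection}\label{projection}

By a divisor we mean a non-empty reduced hypersurface germ.
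Let $D$ be a divisor in $X=(\CC^n,0)$, $n\ge2$, with reduced equation $f$.
By the exact sequence
\[
0\to\Der_X(-\log D)\to\Der_\CC(\OO_X)\to\J_D\to0
\]
and the Auslander--Buchsbaum formula, $D$ is free if and only if $\J_D$ has depth $n-1$.
If $D$ is free and singular, then $\OO_D/\J_D$ is therefore Cohen--Macaulay of dimension $n-2$.
In particular, all associated primes of the preimage $\J'_D\subset\OO_X$ of $\J_D$ have height two.

Let $x_1,\dots,x_{n-1},y$ be coordinates such that $f(0,y)$ has order $m$, and set $R:=\CC\{x_1,\dots,x_{n-1}\}$.
We may take
\begin{equation}\label{weier}
f=y^m+c_1y^{m-1}+\dots+c_m,\quad c_i\in\mm_R^i.
\end{equation}
Let $\Delta\in R$ be the discriminant of this polynomial and $\kappa:=\ord(\Delta)$.
We call the coordinates \emph{admissible} if also $\Delta(x_1,0,\dots,0)$ has order $\kappa$, and we assume this from now on.
Then the same holds for every factor of $\Delta$ with its own order.
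Generic linear coordinates are admissible.
For them Teissier's formula \cite[Ch.~II, Prop.~1.2]{Tei73}, applied to the curve $f(x_1,0,\dots,0,y)=0$, gives
\begin{equation}\label{teissier}
\kappa=\mu+m-1.
\end{equation}

Substitute $x_1=s$ and $x_i=su_i$ for $i\ge2$.
Then $f/s^m$ is a monic polynomial in $y/s$ over $\CC\{s,u\}$ whose discriminant is a unit times a power of $s$.
By Puiseux's theorem with parameters, $f$ has $m$ roots
\[
y_1,\dots,y_m\in sB,\quad B:=\CC\{s^{1/N},u\},\quad N:=m!.
\]
We denote by $v$ the order in $s$.
This is a valuation on $\Frac(B)$ which restricts to $\ord$ on $R$.
Setting $\gamma_{j,k}:=v(y_j-y_k)-1\ge0$ for $j\ne k$, we have
\begin{equation}\label{kappa}
\kappa=m(m-1)+2\sum_{j<k}\gamma_{j,k}.
\end{equation}
The automorphism $\sigma\colon s^{1/N}\mapsto e^{2\pi\sqrt{-1}/N}s^{1/N}$ of $B$ permutes the roots of each irreducible factor of $f$.
We denote by $b\ge r$ the number of its cycles on $\{y_1,\dots,y_m\}$.

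For an irreducible component $\Gamma$ of $\{\Delta=0\}$, let $m-\beta_\Gamma$ be the number of cycles of the monodromy of the roots of $f$ around a general point of $\Gamma$.
We set
\[
\beta:=\sum_\Gamma\beta_\Gamma\mult(\Gamma).
\]
This number is additive over the irreducible components of $D$.

\begin{lem}\label{hurwitz}
We have $\beta\ge m+b-2r\ge m-r$.
\end{lem}

\begin{proof}
Choose a small closed disc $U_1$ in the $x_1$-line and then a small polydisc $U'$ in the variables $x_2,\dots,x_{n-1}$ such that $\Delta$ has no zeros on $\p U_1\times U'$.
Over $U^*:=(U_1\times U')\setminus\{\Delta=0\}$ the divisor $D$ is an $m$-sheeted covering.
It has $r$ connected components, since by Riemann's extension theorem each of them defines a factor of $f$.

For general $t\in U'$, the fundamental group of the fiber $U^*_t$ surjects onto that of $U^*$.
Indeed, off a hypersurface in $U'$ the map $U^*\to U'$ is a fiber bundle, with a section given by a point of $\p U_1$.
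The fundamental group of this bundle surjects onto $\pi_1(U^*)$.
It is generated by loops in the fiber and loops in the section, and the latter are contractible in $U^*$.

The covering of $U_t^*$ thus extends to a branched covering $S\to U_1$ by a compact surface with $r$ connected components.
Moving $t$ to $0$ shows that $S$ has $b$ boundary circles.
By admissibility, $U_1\times\{t\}$ meets each $\Gamma$ transversally in $\mult(\Gamma)$ general points.
The Riemann--Hurwitz formula gives $m-\beta=\chi(S)\le2r-b$.
\end{proof}

Elements $h$ of the total ring of fractions $\Frac(R)[y]/\ideal{f}$ of $\OO_D$ have values $h(y_j)\in\Frac(B)$, and $\sigma(h(y_j))=h(\sigma(y_j))$.
Consider the elements $p_0:=1$ and $p_i:=-f_{x_i}/f_y$ for $i=1,\dots,n-1$, and the fractional ideal
\[
L:=f_y^{-1}\J_D=\sum_{i=0}^{n-1}\OO_Dp_i.
\]
It is a finite $R$-module of rank $m$, generated by the \emph{monomials} $y^ap_i$.
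By the depth criterion above,
\begin{equation}\label{free}
D\text{ is a free divisor}\iff L\text{ is a free $R$-module}.
\end{equation}

For $i\ge1$ we have $p_i(y_j)=\p y_j/\p x_i$, where
\[
\frac\p{\p x_1}=\frac\p{\p s}-\frac1s\sum_{i\ge2}u_i\frac\p{\p u_i},\qquad
\frac\p{\p x_i}=\frac1s\frac\p{\p u_i},\quad i\ge2.
\]
These derivations map $sB$ to $B$ and lower $v$ by at most one, an observation familiar from the theory of saturation of Zariski and Pham--Teissier.
Therefore
\begin{equation}\label{points}
P_j:=\bigl(y_j/s,\,p_1(y_j),\dots,p_{n-1}(y_j)\bigr)\in B^n,\qquad v(P_j-P_k)\ge\gamma_{j,k},
\end{equation}
where the inequality is meant for each entry.

If $D$ is free and $h_1,\dots,h_m$ is an $R$-basis of $L$, we set
\[
w:=v\bigl(\det(h_l(y_j))_{j,l}\bigr).
\]
This does not depend on the basis, and any $m$ elements of $L$ give a determinant of order at least $w$.

\begin{prp}\label{formula}
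Any divisor $D$ satisfies $\kappa=2\delta+\beta$.
If $D$ is free, then
\[
\tau=\frac\kappa2+w,\qquad\eps=\frac\beta2+w.
\]
\end{prp}

\begin{proof}
By \eqref{weier}, $\mm_R\OO_D$ is a reduction of the maximal ideal of $\OO_D$.
So a finite $\OO_D$-module $M$ of dimension at most $n-2$ has the same multiplicity in dimension $n-2$ over $\OO_D$ and over $R$.
By the associativity formula this means that
\begin{equation}\label{assoc}
\sum_Z\length(M_Z)\mult(Z)=\sum_\Gamma\length_{R_\Gamma}(M_\Gamma)\mult(\Gamma),
\end{equation}
where $Z$ and $\Gamma$ run through the height one primes of $\OO_D$ and $R$.
Over the discrete valuation ring $R_\Gamma$, the discriminant of $\OO_{\tilde D}$ has valuation $\beta_\Gamma$, as ramification is tame.
Hence $\Delta$ has valuation $2\length_{R_\Gamma}(\OO_{\tilde D}/\OO_D)_\Gamma+\beta_\Gamma$.
Summing with weights $\mult(\Gamma)$ yields $\kappa=2\delta+\beta$.

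Now let $D$ be free, and let $A$ be the matrix expressing the $R$-basis $f_yh_1,\dots,f_yh_m$ of $\J_D$ in the basis $1,y,\dots,y^{m-1}$ of $\OO_D$.
Then $\tau=\ord(\det A)$ by \eqref{assoc}.
Evaluating at the roots gives
\[
\det(h_l(y_j))\prod_jf_y(y_j)=\det(A)\prod_{j<k}(y_k-y_j).
\]
Applying $v$, we find $w+\kappa=\tau+\kappa/2$.
The formula for $\eps=\tau-\delta$ follows.
\end{proof}

\section{Orders of determinants}\label{alternants}

In this section $D$ is free.
By Nakayama's lemma we may choose the basis $h_1,\dots,h_m$ of $L$ to consist of monomials.
Let $a_l$ be the exponent of $y$ in $h_l$.
Each exponent occurs at most $n$ times, so
\begin{equation}\label{psi}
\sum_la_l\ge\psi_n(m):=\sum_{i=0}^{m-1}\left\lfloor\frac in\right\rfloor\ge\frac{m(m-n)}{2n}.
\end{equation}
The last inequality holds because the residues of $0,\dots,m-1$ modulo $n$ have mean at most $(n-1)/2$.
Note that $\psi_n(m)>0$ exactly if $m>n$.

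\begin{lem}\label{cycles}
Let $e_1,\dots,e_m$ be integers such that $h_l(y_j)\in s^{e_l}B$ for all $j,l$.
Then
\[
w\ge\sum_le_l+\frac{m-b}2.
\]
If $w=(m-b)/2$, then any $b$ rows of $(h_l(y_j))_{j,l}$ belonging to different cycles of $\sigma$ remain linearly independent over $\CC\{u\}$ after setting $s=0$.
\end{lem}

\begin{proof}
Divide the $l$th column by $s^{e_l}$.
The rows belonging to a cycle of length $c$ are then $\rho,\sigma\rho,\dots,\sigma^{c-1}\rho$ for some $\rho\in B^m$ fixed by $\sigma^c$.
Thus
\[
\rho=\sum_{k=0}^{c-1}s^{k/c}\rho_k,\quad\rho_k\in\CC\{s,u\}^m.
\]
An invertible row operation over $\CC$ turns these rows into the rows $s^{k/c}\rho_k$.
So the cycle contributes a factor $s^{(c-1)/2}$ to the determinant, which proves the inequality.
For the last claim take all $e_l=0$.
If $w=(m-b)/2$, then the matrix of all the $\rho_k$ has non-zero determinant at $s=0$, where $\rho_0$ agrees with $\rho,\dots,\sigma^{c-1}\rho$.
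\end{proof}

\begin{prp}\label{first}
Any free divisor in $(\CC^n,0)$ satisfies $\eps\ge m-r+\psi_n(m)$.
\end{prp}

\begin{proof}
The case $n=1$ is trivial.
For $n\ge2$, Lemma~\ref{cycles} applies with $e_l=a_l$ by \eqref{points}.
Together with Proposition~\ref{formula}, Lemma~\ref{hurwitz} and \eqref{psi} it gives
\[
\eps=\frac\beta2+w\ge\frac{m+b-2r}2+\psi_n(m)+\frac{m-b}2.\qedhere
\]
\end{proof}

Next we take the contact of the roots into account.
Let $V\subset\CC[T_0,\dots,T_{n-1}]$ be the span of all monomials $T_0^a$ and $T_0^aT_i$ with $a\ge0$ and $i\ge1$.
Then
\begin{equation}\label{H}
h_l(y_j)=s^{a_l}H_l(P_j)
\end{equation}
for certain monomials $H_l\in V$.
Subtracting the $j$th row from all others and using \eqref{points}, we see that
\begin{equation}\label{star}
w\ge\sum_{k\ne j}\gamma_{j,k}\quad\text{for each }j.
\end{equation}
The following estimate involves all pairs of roots at once.

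\begin{lem}\label{contact}
We have $v\bigl(\det(H_l(P_j))\bigr)\ge\frac1n\sum_{j<k}\gamma_{j,k}$.
\end{lem}

\begin{proof}
Consider the polynomial $G:=\det(H_l(Q_j))$ in $m$ variable points $Q_j\in\CC^n$.
For a real number $\gamma>0$ write $j\sim k$ if $j=k$ or $\gamma_{j,k}\ge\gamma$.
This is an equivalence relation because $v$ is a valuation.
Set
\[
E_\gamma:=\{Q\in(\CC^n)^m\mid Q_j=Q_k\text{ whenever }j\sim k\},\quad
N_\gamma:=\#\{j<k\mid\gamma_{j,k}\ge\gamma\}.
\]

We claim that $G$ has order at least $N_\gamma/n$ at every point of $E_\gamma$.
By Laplace expansion, $G$ is a signed sum of products of minors, with one minor for each equivalence class of rows.
It suffices to show that a minor belonging to a class of size $c$ has order at least $\binom c2/n$.
Since $V$ is invariant under translations, we may assume that the common position of the points of this class is the origin, provided that we allow arbitrary elements of $V$ in the columns.
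By multilinearity the minor is a linear combination of determinants formed from $c$ distinct monomials of $V$.
Now $V$ has one monomial of degree $0$ and $n$ monomials of each positive degree.
Such a determinant is thus homogeneous of degree at least $\sum_{i=0}^{c-1}\lceil i/n\rceil\ge\binom c2/n$, and the claim follows.

We now choose coordinates adapted to all $E_\gamma$ simultaneously.
For each $j\ge2$ pick $j'<j$ such that $g_j:=\gamma_{j,j'}$ is maximal.
The entries of $W_1:=Q_1$ and $W_j:=Q_j-Q_{j'}$ form linear coordinates on $(\CC^n)^m$.
We have $g_j\ge\gamma$ if and only if $j$ is not the least element of its class, and in this case $j'\sim j$.
Hence $E_\gamma$ is defined by the vanishing of the $W_j$ with $g_j\ge\gamma$.
Consider a monomial occurring in $G$ in these coordinates, and let $d_j$ be its degree in $W_j$.
By the claim,
\[
\sum_{j\ge2,\ g_j\ge\gamma}d_j\ge\frac{N_\gamma}n\quad\text{for all }\gamma>0.
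\]
Integrating over $\gamma$ gives $\sum_{j\ge2}d_jg_j\ge\frac1n\sum_{j<k}\gamma_{j,k}$.
By \eqref{points}, the value of the monomial at $(P_1,\dots,P_m)$ has order at least $\sum_{j\ge2}d_jg_j$.
\end{proof}

Combining Lemma~\ref{contact} with \eqref{H}, \eqref{psi} and \eqref{kappa}, we obtain

\begin{prp}\label{second}
Any free divisor in $(\CC^n,0)$, $n\ge2$, satisfies
\[
\pushQED{\qed}
w\ge\psi_n(m)+\frac1n\sum_{j<k}\gamma_{j,k}\ge\frac{\kappa-(n-1)m}{2n}.\qedhere
\popQED
\]
\end{prp}

\section{Products of divisors}\label{products}

A divisor $D$ is unsuspended if and only if all logarithmic derivations vanish at the origin (see \cite[(3.5), (3.6)]{Sai80}).
By Saito's criterion \cite[(1.8)]{Sai80}, $n$ logarithmic derivations form a basis of $\Der_X(-\log D)$ if and only if their determinant is a unit times $f$.
Thus
\begin{equation}\label{nm}
n\le m\quad\text{if $D$ is free and unsuspended.}
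\end{equation}
Suspension affects neither freeness nor the numbers $m,r,\mu,\tau,\delta$.

Products are called splayed divisors by Faber.
A product is free if and only if both factors are free (see \cite[\S4.1]{Fab13}).
The components of its singular locus are suspensions of those of the factors, and products of an irreducible component of $D_1$ with one of $D_2$.
The latter are nodal, so the defect is additive.
By induction on $n$, every free divisor is a suspension of a product of indecomposable free divisors, whose defects sum to $\eps$.

\begin{lem}\label{split}
Let $D=D'\cup D''$ be a free divisor, where the divisors $D'$ and $D''$ have no common component.
If all components of $D'\cap D''$ are nodal for $D$, then $D$ is a product.
\end{lem}

\begin{proof}
By Faber's criterion (see \cite[\S3.3]{Fab13}) it suffices to show that
\[
\Der_X(-\log D')+\Der_X(-\log D'')=\Der_\CC(\OO_X).
\]
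Write $f=gh$ where $g$ and $h$ define $D'$ and $D''$, and let $\xi\in\Der_\CC(\OO_X)$.
We verify that $h\xi(g)\in\J'_D$ by localizing at each associated prime $\pp$ of $\J'_D$.
If $g\notin\pp$, then $h=f/g\in(\J'_D)_\pp$.
If $h\notin\pp$, then $g\in(\J'_D)_\pp$, and we use $h\xi(g)=\xi(f)-g\xi(h)$.
Otherwise $\pp$, having height two, defines a component of $D'\cap D''$.
This component is nodal, so $(\J'_D)_\pp=\pp_\pp$ contains $h$.

Hence $h\xi(g)\equiv\eta(f)=h\eta(g)+g\eta(h)$ modulo $gh$ for some derivation $\eta$.
As $g$ and $h$ are coprime, $h$ divides $\eta(h)$ and $g$ divides $(\xi-\eta)(g)$.
\end{proof}

\begin{lem}\label{generic}
Let $D$ be a free divisor, $Z$ a component of $\Sing D$, and $m_Z\ge2$ the multiplicity of $D$ at a general point of $Z$.
Then $\eps_Z\ge m_Z-2$, and $\eps_Z=0$ if and only if $Z$ is nodal.
\end{lem}

\begin{proof}
Move the origin to a general point of $Z$.
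Then $Z=\Sing D$ is smooth, $m=m_Z$ and $\eps=\eps_Z$.
Choose coordinates such that $Z=\{x_1=y=0\}$ and \eqref{weier} holds, with $c_i\in\ideal{x_1^i}$.
Moving along $Z$ once more, we may assume that $\Delta$ is a unit times $x_1^\kappa$.
The coordinates are then admissible, and the roots lie in $x_1\CC\{x_1^{1/N},x_2,\dots,x_{n-1}\}$.
So do their derivatives with respect to $x_2,\dots,x_{n-1}$.
All monomials other than $p_0$ and $p_1$ therefore take values in $sB$.
Proposition~\ref{formula} and Lemma~\ref{cycles} give $\eps\ge w\ge m-2$.
If $m=2$, then $D$ is a suspension of the curve $y^2=x_1^\kappa$ with $\kappa\ge2$.
Its defect $\lfloor(\kappa-1)/2\rfloor$ vanishes exactly for the node.
\end{proof}

\begin{prp}\label{components}
Any indecomposable free divisor satisfies $r\le2\eps+1$.
\end{prp}

\begin{proof}
Form a graph whose vertices are the irreducible components of $D$ as follows.
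For each non-nodal $Z$, join the $r_Z$ components containing $Z$ by a path with $r_Z-1$ edges.
By Lemma~\ref{split} this graph is connected, so it has at least $r-1$ edges.
By Lemma~\ref{generic},
\[
r_Z-1\le m_Z-1\le\eps_Z+1\le2\eps_Z
\]
for each non-nodal $Z$.
Summing over these $Z$ gives $r-1\le2\eps$.
\end{proof}

\section{Divisors of defect one}\label{defectone}

\begin{prp}\label{list}
Any indecomposable free divisor $D$ with $\eps=1$ is isomorphic to one of the germs listed in Theorem~\ref{one}.
\end{prp}

\begin{proof}
There is exactly one non-nodal $Z$, and it is smooth.
By Lemma~\ref{split} it lies in all irreducible components of $D$.
We compute the invariants of \S\ref{projection} in generic coordinates, so that $\beta/2+w=1$.
The coordinates $x,y,z,t$ in the normal forms below are unrelated to these.

Let $n=2$.
Then $m\le3$ by Lemma~\ref{generic}.
If $m=2$, the proof of that lemma shows that $D$ is a cusp or a tacnode.
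If $m=3$, then $\psi_2(3)=1$, and Propositions~\ref{first} and \ref{second} give $r=3$ and $\gamma_{j,k}=0$ for all $j\ne k$.
So $D$ is an ordinary triple point.

Let $n\ge3$.
By \eqref{nm} and Propositions~\ref{first} and \ref{components}, the triple $(n,m,r)$ is $(3,3,3)$, $(3,3,2)$ or $(4,4,3)$.
We first show that for $n=3$ the equation can be brought to one of the forms
\begin{equation}\label{prenormal}
xy(x+y\ell),\quad y(x^2+y\ell),\quad y(x^2+y^2\ell),\quad y(x^2+y\ell^2),
\end{equation}
where $\ell\in\CC\{y,z\}$ has order one.

\emph{The case $(3,3,3)$.}
The components $D_1,D_2,D_3$ are smooth, and $\gamma_{j,k}+1$ is the order of the equation of $D_k$ on $D_j$.
By \eqref{star} and $w\le1$ we may assume that $\gamma_{1,2}=\gamma_{2,3}=0$ and $\gamma_{1,3}\le1$.
Choose coordinates with $D_1=\{x=0\}$ and $D_2=\{y=0\}$.
Since $D_3$ contains $Z=D_1\cap D_2$ and is transversal to $D_2$, it is defined by $x+y\ell(y,z)$ with $\ord(\ell)=\gamma_{1,3}$.
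If $\ell$ were a unit, $D$ would be suspended.
So $\ord(\ell)=1$.

\emph{The case $(3,3,2)$.}
There is a smooth component $D_1$ with root $y_1$, and a component $D_2=\{g=0\}$ of multiplicity two with roots $y_2,y_3$.
Lemma~\ref{hurwitz} gives $\beta\ge1$, so $w\le1/2$.
By \eqref{star}, the integer $\ord(g|_{D_1})=2+\gamma_{1,2}+\gamma_{1,3}$ equals $2$, and $\gamma_{2,3}\le1/2$.
By Weierstrass preparation and completing the square we may therefore assume that $D_1=\{y=0\}$ and $g=x^2+h(y,z)$.
Applying \eqref{teissier} and \eqref{kappa} to $D_2$, we find
\[
\ord(h)=\mu(D_2)+1=\kappa(D_2)=2+2\gamma_{2,3}\in\{2,3\}.
\]
Moreover $y$ divides $h$, since otherwise $g|_{D_1}$ would be reduced and $Z$ would be nodal.
If $\ord(h)=2$, this gives $h=y\ell$.
If $\ord(h)=3$, then $w=1/2$ by \eqref{star}, and hence $\beta(D_2)=\beta=1$.
Proposition~\ref{formula} yields $\delta(D_2)=1$.
So $D_2$ is not normal, $h$ has a multiple factor, and $h=y^2\ell$ or $h=y\ell^2$.

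\emph{Normal forms for $n=3$.}
In \eqref{prenormal}, a unit factor of $\ell$ can be removed by rescaling $x$ and $f$.
Since $D$ is unsuspended, it follows that $k:=\ord\ell(0,z)$ is finite.
If $k=1$, we take $\ell$ as the coordinate $z$ and arrive at the listed equations.
Suppose that $k\ge2$.
By Weierstrass preparation and a change of $z$ we may assume that $\ell=y+z^k$.
Then $f_z=zq$ for some $q\in\OO_X$, and $\Sing D\subset\{x=y\ell=0\}$ meets $\{z=0\}$ only in the origin.
So $z$ lies in no associated prime of $\J'_D$, and $q\in\J'_D$.
Writing $q\equiv\xi(f)$ modulo $f$, we obtain a logarithmic derivation $\p_z-z\xi$ which does not vanish at the origin.
This is a contradiction.

\emph{The case $(4,4,3)$.}
There are smooth components $D_1,D_2$ with roots $y_1,y_2$, and a component $\{g=0\}$ of multiplicity two with roots $y_3,y_4$.
Equality holds throughout the proof of Proposition~\ref{first}.
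So $w=(m-b)/2$, and the monomial basis of $L$ is $p_0,\dots,p_3$.
Write $y_j=s\varphi_j(u)$ plus terms of higher order in $s$.
The graph of $s\varphi_j(u)$ is a piece of the tangent cone of $D$, and its partial derivatives are the $p_i(y_j)|_{s=0}$.
By Lemma~\ref{cycles}, the reduced tangent cone has $b$ linearly independent conormal vectors, one for each cycle of $\sigma$.
In particular $D_1$ and $D_2$ are transversal, and the initial form of $f$ cannot be written as a polynomial in fewer than $b$ linear forms.

Choose coordinates with $D_1=\{x=0\}$ and $D_2=\{y=0\}$.
Since $g$ has order two and vanishes on $Z=D_1\cap D_2$, we have $g=xg_1+yg_2$ with $g_1,g_2\in\mm_X$.
If $b=3$, then $\sigma$ exchanges $y_3$ and $y_4$, so $\varphi_3=\varphi_4$.
The initial form of $g$ is then the square of a linear form, necessarily one in $x$ and $y$.
So the initial form of $f$ involves only $x$ and $y$, which is impossible.
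Hence $b=4$, the functions $x,y,g_1,g_2$ are coordinates, and $f=xy(xg_1+yg_2)$.
\end{proof}

\section{Extremal examples}\label{examples}

\begin{exa}\label{reducible}
For $k\ge0$ consider the divisor in $(\CC^{3k+1},0)$ defined by
\[
f=z\prod_{i=1}^kt_i(y_iz+x_it_i).
\]
The $3k+1$ logarithmic derivations
\[
z\p_z+\sum_ix_i\p_{x_i},\quad x_i\p_{x_i}+y_i\p_{y_i},\quad t_i\p_{t_i}+y_i\p_{y_i},\quad t_i\p_{y_i}-z\p_{x_i}
\]
have determinant $\pm f$, so $D$ is free and unsuspended.
It is normal crossing where $z\ne0$, and $f/z$ restricts to $\prod_ix_it_i^2$ on $\{z=0\}$.
Hence the non-nodal $Z$ are the $k$ linear spaces $\{z=t_i=0\}$.
At their general points $D$ is a suspended ordinary triple point, so $\eps=k$.
They connect all components of $D$, so $D$ is not a product.
Thus $D$ is indecomposable with $n=3\eps+1$.
\end{exa}

\begin{exa}\label{irreducible}
The discriminant of $t^{n+1}+x_1t^{n-1}+\dots+x_n$ is an irreducible free divisor in $(\CC^n,0)$ of multiplicity $n$ (see \cite{Sai80}).
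In codimension one it has nodes, at polynomials with two double roots, and cusps, at polynomials with a triple root $t$.
For $n\ge3$ the cuspidal locus has a finite birational parametrization by $t,x_1,\dots,x_{n-3}$.
Under it the maximal ideal generates $\ideal{x_1,\dots,x_{n-3},t^{n-1}}$, so this locus has multiplicity $n-1$.
Thus $\eps=n-1$, which also holds for $n=1,2$.
If $D$ were suspended from dimension $n'<n$, Proposition~\ref{first} would give $\eps\ge n-1+\psi_{n'}(n)\ge n$.
So $D$ is indecomposable with $n=\eps+1$.
\end{exa}

\begin{exa}\label{asymptotic}
Fix $n\ge2$, and let $m=nd$ with $d\ge2$.
Consider the hypersurface parametrized by $t,x_2,\dots,x_{n-1}$ through
\[
x_1=t^m,\qquad y=t^{m+1}+t^{m+d}+\sum_{i=2}^{n-1}x_it^{m+id}.
\]
Let $D$ be its germ at a general point of $\{x_1=y=0\}$.
It is irreducible of multiplicity $m$.
It is free because the reflexive sheaf of logarithmic derivations is locally free outside a set of codimension three.
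The translated coordinates are admissible, with $\kappa=m^2-1$ and $\beta=m-1$.
Hence $\delta=m(m-1)/2$.
A generic plane section is a branch with characteristic exponents $(m,m+1)$, so $\mu=m(m-1)$.

The module $L$ contains the elements
\[
q_0:=1,\quad q_1:=mx_1p_1-(m+1)y=(d-1)t^{m+d}+\cdots,\quad q_i:=p_i=t^{m+id},
\]
where $2\le i<n$.
For $0\le a<d$ and $0\le i<n$, the $t$-order of $y^aq_i$ is less than $(a+2)m$ and congruent to $a+id$ modulo $m$.
These residues are pairwise distinct.
The roots $y_j$ arise by multiplying $t$ by the $m$th roots of unity.
So the leading terms of the columns of $((y^aq_i)(y_j))$ form a Vandermonde matrix up to non-zero column factors, and $w\le n\binom d2+2m$.
Together with Proposition~\ref{second} this shows that $w=m^2/(2n)+O(m)$ as $d\to\infty$.
By Proposition~\ref{formula},
\[
\eps=\frac{m^2}{2n}+O(m),\qquad\tau=\frac{(n+1)m^2}{2n}+O(m).
\]
\end{exa}

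The last example shows that two features of Theorem~\ref{one} do not persist for larger defect.

\begin{exa}\label{moduli}
Let $R=\CC\{x,z\}$.
For the following divisors all roots lie in $R$, so $\beta=0$ and evaluation at the roots embeds $L$ in $R^m$.

First consider $y(y^2-x^2)(y-(2+z)x)$, a version of the four lines example of Calder\'on-Moreno~\cite{Cal99}.
The vectors $1,p_1,yp_1/x,p_2/x$ form a basis of $R^4$, and all other monomials lie in $xR^4$.
So $1,p_1,yp_1,p_2$ is a basis of $L$.
By \eqref{free} and Proposition~\ref{formula}, the divisor is free with $\eps=2$.
It is not quasihomogeneous: the flow of an Euler derivation with positive weights would move the points of the $z$-axis, along which the cross ratio varies.

Next, for $k\ge1$, consider
\[
(y-x(x+z^k))\,y\,(y^2-x^2)\,(y-(2+z)x).
\]
The vector of roots is $\lambda x+\nu x^2$ with $\lambda=(z^k,0,1,-1,2+z)$ and $\nu=(1,0,0,0,0)$.
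The elements
\[
1,\quad p_1,\quad yp_1,\quad p_2,\quad xp_1-y
\]
of $L$, divided by $1,1,x,x,x^2$ respectively, are congruent to $1,\lambda,\lambda^2,\p_z\lambda,\nu$ modulo $x$.
These vectors are independent at the origin.
So the span of the five elements contains $x^2R^5$, and with it all monomials.
The divisor is therefore free with $\eps=4$.
Exactly one pair of its smooth components meets in a reducible curve, namely in the plane curve $x(x+z^k)=0$, whose branches have linking number $k$.
Hence free divisors of defect four in $(\CC^3,0)$ have infinitely many topological types.
\end{exa}

\section{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{main}]
The three inequalities are given by \eqref{nm}, Proposition~\ref{first} and Proposition~\ref{components}.
Examples~\ref{reducible} and \ref{irreducible} provide the extremal germs.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{structure}]
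Write $D$ as a suspension of a product of indecomposable free divisors of defects $\eps_i$, where $\sum_i\eps_i=\eps$.
By Theorem~\ref{main}, each factor with $\eps_i=0$ is the origin in $(\CC,0)$, so these factors form a normal crossing divisor.
For each other factor, both the multiplicity and the number of variables are at most $3\eps_i+1\le4\eps_i$.
If $D$ is normal crossing in codimension one, then $\eps=0$ and there are no such factors.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{one}]
By Proposition~\ref{list} it remains to check the listed germs.
The plane curves are clear, and the germ with $n=4$ is the case $k=1$ of Example~\ref{reducible}.
By Saito's criterion, bases of logarithmic derivations for $n=3$ are
\begin{align*}
&x\p_x+y\p_y,\quad y\p_y-z\p_z,\quad(x+yz)\p_z&&\text{for }xy(x+yz),\\
&ax\p_x+2y\p_y,\quad cx\p_x+2z\p_z,\quad cy^az^{c-1}\p_x-2x\p_z&&\text{for }y(x^2+y^az^c).
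\end{align*}
So these four surfaces are free and unsuspended.
In each of them the $z$-axis is the only non-nodal $Z$.
It lies in all components, so none of them is a product.
In the order of the list, the transversal type is an ordinary triple point, a tacnode, an ordinary triple point and a tacnode.
Hence $\eps=1$.
The four surfaces are distinguished by this type together with the number of components of $\Sing D$, which is $2,1,1,2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ratio}]
Part (a) follows from Proposition~\ref{first} and \eqref{psi}.
In generic coordinates, Propositions~\ref{formula} and \ref{second} give
\[
2n\eps\ge2nw\ge\kappa-(n-1)m\ge2\delta-(n-1)m,
\]
which is (b).
Using also \eqref{teissier}, they give
\[
2n\tau=n\kappa+2nw\ge(n+1)\kappa-(n-1)m=(n+1)\mu+2m-n-1,
\]
which is (c).
A singular $D$ is a suspension of an unsuspended free divisor in $(\CC^{n'},0)$, $2\le n'\le n$, with the same $m$, $\mu$ and $\tau$.
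By \eqref{nm} we have $2m-n'-1>0$.
Applying (c) to this divisor yields
\[
\frac\mu\tau<\frac{2n'}{n'+1}\le\frac{2n}{n+1}.
\]
The sequence in Example~\ref{asymptotic} has the stated limits.
\end{proof}

\end{document}
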